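\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{conj}[subsubsection]{Conjecture}
\newtheorem{quest}[subsubsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\sssec}{\subsubsection{}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\uc}{uc}
\DeclareMathOperator{\ch}{ch}
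\DeclareMathOperator{\td}{td}

\begin{document}

\title{Cyclic tensor powers and the Ulrich complexity of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an Ulrich bundle on a smooth nondegenerate complete intersection of dimension $n$ and codimension $c\geq 1$ has rank at least $2^{\lfloor (n-1)/2\rfloor}/n^{2c}$, for all degrees and in every characteristic.
The growth rate $2^{n/2}$ that Buchweitz, Greuel and Schreyer predicted for hypersurfaces is thus a lower bound in each fixed codimension, and we prove that it remains one for $c=o(n)$.
The main tool is a vanishing theorem for tensor products of Ulrich bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the smallest possible rank of an \emph{Ulrich bundle on a complete intersection}.

We identify certain Chern numbers of such a bundle with dimensions of cohomology groups.
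From their nonnegativity we deduce that the rank is exponential in the dimension of the variety, with the expected base $\sqrt2$, provided that the codimension is small compared with the dimension.
No condition is imposed on the degrees of the equations.

\subsection{Ulrich complexity}

\sssec
Let $X\subset\PP^N$ be a smooth projective variety of dimension $n\geq1$ over an algebraically closed field $k$.
A nonzero vector bundle $E$ on $X$ is an \emph{Ulrich bundle} if
$$
H^*(X,E(-t))=0\qquad\text{for }1\leq t\leq n;
$$
see \cite{es03,be18}.
The \emph{Ulrich complexity} $\uc(X)$ is the least rank of such a bundle.
It is finite for complete intersections, by a theorem of Herzog--Ulrich--Backelin \cite{hub91}.
Throughout the paper we put
$$
m:=\left\lfloor\frac{n-1}{2}\right\rfloor .
$$

\sssec
On a hypersurface, an Ulrich bundle is the same thing as a matrix factorization of the equation in which one of the two matrices is linear.
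The conjecture of Buchweitz--Greuel--Schreyer on ranks of maximal Cohen--Macaulay modules then specializes as follows.

\begin{conj}[\cite{bgs87}]\label{conj:BGS}
If $X\subset\PP^{n+1}$ is a smooth hypersurface of degree at least $2$, then $\uc(X)\geq 2^m$.
\end{conj}

Equality holds for quadrics, where the spinor bundles have rank $2^m$.

\subsection{Complete intersections}

\sssec\label{sssec:setting}
From now on, $X\subset\PP^{n+c}$ is a smooth complete intersection of $c\geq1$ hypersurfaces of degrees
$$
d:=d_1\geq d_2\geq\dots\geq d_c\geq2 .
$$
The problem of bounding $\uc(X)$ from below in this generality was taken up by Lopez--Raychaudhury \cite{lr26}.
In view of Conjecture \ref{conj:BGS}, the basic question is the following.

\begin{quest}\label{quest}
Fix $c$. Does $\uc(X)$ grow at least like $2^{n/2}$, up to a subexponential factor, uniformly in the degrees $d_1,\dots,d_c$?
\end{quest}

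\sssec
Here are the closest earlier results known to us.
\begin{itemize}
\item For hypersurfaces, Bl\"aser--Eisenbud--Schreyer \cite{bes17} proved that $\uc(X)\geq\sqrt{n+2}-1$.
Over $\mathbb C$, Lopez--Raychaudhury--Takahashi \cite{lrt26} improved this to a linear bound, namely $\uc(X)\geq 2m$ for $n\geq43$.
\item For complex complete intersections of dimension $n\geq5$, one has $\uc(X)\geq4$ by \cite{lr26}.
\item For an intersection of two quadrics of odd dimension, Eisenbud--Schreyer \cite{es22} proved that $\uc(X)=2^m$.
\item Divisibility constraints on the rank are obtained in \cite{kth26,ci26}.
They give exponential bounds under arithmetic conditions on the multidegree.
For instance, \cite{ci26} makes use of primes that divide exactly one of the degrees, and confirms Conjecture \ref{conj:BGS} for $n$ odd and $d\equiv2\pmod 4$.
\end{itemize}

Our main theorem answers Question \ref{quest} affirmatively.

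\begin{mainthm}\label{mainthm:A}
Let $X$ be as in Section \ref{sssec:setting}, over a field of any characteristic. Then
$$
\uc(X)\geq\frac{2^m}{n^{2c}},
\qquad\text{and}\qquad
\uc(X)\geq(2\tau^2)^m(1-\tau)^{2c}\quad\text{for every }0<\tau<1 .
$$
\end{mainthm}

\sssec
The second inequality allows the codimension to grow.
Letting $\tau$ tend to $1$, we get
$$
\uc(X)\geq 2^{\,n/2-o(n)}\qquad\text{whenever } c=o(n).
$$
Taking $\tau=7/8$, we get $\uc(X)\geq(3/2)^m\,64^{-c}$, and therefore
$$
\uc(X)\geq\tfrac23\,(9/8)^{n/4}\qquad\text{whenever } c\leq n/24 .
$$
Quadrics and intersections of two quadrics show that the base $\sqrt2$ is optimal for $c=1$ and $c=2$.

\subsection{Dependence on the multidegree}

\sssec
What our proof measures is not the number of equations, but the quantity
\begin{equation}\label{eqn:w-lambda}
\lambda:=\frac{2w}{d},\qquad\text{where}\quad w:=\sum_{j=1}^c(d_j-1).
\end{equation}
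We have $1\leq\lambda<2c$, and equations whose degree is small compared with $d$ contribute little to $\lambda$.
Write $(\nu)_{s}:=\nu(\nu+1)\cdots(\nu+s-1)$.
Theorem \ref{mainthm:A} will be deduced from the following statement.

\begin{mainthm}\label{mainthm:B}
Let $E$ be an Ulrich bundle of rank $r$ on $X$.
\begin{enumerate}
\item Suppose that $\operatorname{char}k\neq2$, and let $e\geq1$ be an integer such that $d_1=\dots=d_e$. Then
$$
r\geq 2^{\,m+1-e}\,\frac{(e)_{2m}}{(\lambda)_{2m}} .
$$
\item Suppose that $\operatorname{char}k\neq3$. Then
$$
r^2\geq 4^m\,\frac{(2m)!}{(2\lambda)_{2m}} .
$$
\end{enumerate}
\end{mainthm}

For an intersection of $c$ quadrics we have $\lambda=c$, and we may take $e=c$.
The polynomial factor then disappears: $\uc(X)\geq2^{\,m+1-c}$ in characteristic different from $2$.

\sssec
These estimates say nothing when $\lambda$ is large compared with $n$.
In that range we only have a linear bound.

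\begin{mainthm}\label{mainthm:C}
For every $X$ as in Section \ref{sssec:setting}, we have $\uc(X)\geq m+1$.
\end{mainthm}

\begin{rem}
We do not prove the exact inequality $\uc(X)\geq2^m$.
Nor do we know whether there is an exponential bound that is independent of the codimension.
\end{rem}

\subsection{Chern numbers as dimensions}

We now describe the proof of Theorem \ref{mainthm:B}.

\sssec
Let $q\in\{2,3\}$ be invertible in $k$, and let $V\subset E^{\otimes q}$ be a nontrivial eigenbundle of the cyclic permutation.
For $q=2$ this is $\Lambda^2E$.
Its Chern character is
$$
\ch(V)=\frac1q\big(\ch(E)^q-\psi^q\ch(E)\big),
$$
where $\psi^q$ is the Adams operation.
For $n$ odd, $\ch(E)/r$ depends only on the multidegree.
So, for a bundle $F$ on $X$, the number $q\,\chi(V\otimes F)$ has the form $r^q\alpha-r\beta$ with $\alpha$ and $\beta$ independent of $E$.
If we can control its sign, we obtain a bound on $r$.

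\sssec
We do so by finding bundles $F$ such that $E^{\otimes q}\otimes F$ has cohomology in a single degree (Theorem \ref{thm:vanishing}).
The same then holds for the summand $V\otimes F$, and hence $r^{q-1}\geq\beta/\alpha$.
For a suitable $F$, the ratio $\beta/\alpha$ can be estimated by means of the differential equation satisfied by the powers of the secant.

\sssec
The idea of bounding ranks through the eigenspaces of a permutation on a tensor power is due to Walker \cite{wa17}, who used it to prove the total rank conjecture.
The corresponding description of $\psi^q$ goes back to Atiyah \cite{at66}.
Our bundles $F$ are pullbacks of the supernatural bundles that Eisenbud--Schreyer \cite{es09} paired with free resolutions to prove the Boij--S\"oderberg conjectures.
The Chern character of $E$ and its product expansion were computed for hypersurfaces in \cite{lrt26}.
Like that paper, our proof of Theorem \ref{mainthm:C} rests on the vanishing of Chern classes above the rank.

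\subsection{Outline of the paper}

\begin{itemize}
\item Section \ref{sec:prelim} recalls what we need about Ulrich bundles and supernatural bundles, and puts the Riemann--Roch formula in a convenient form.
\item Section \ref{sec:vanishing} proves the vanishing theorem and derives an inequality for the rank.
\item Section \ref{sec:estimates} estimates the two sides of this inequality and proves Theorems \ref{mainthm:B} and \ref{mainthm:A}.
\item Section \ref{sec:any-codim} proves Theorem \ref{mainthm:C}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We keep the notation of Section \ref{sssec:setting} and of \eqref{eqn:w-lambda}.
Let $\delta:=d_1\cdots d_c$ be the degree of $X$, and fix a finite linear projection $\pi:X\to\PP^n$.
By adjunction,
\begin{equation}\label{eqn:adjunction}
\omega_X\simeq\CO_X(w-n-1)\simeq(\pi^*\omega_{\PP^n})(w).
\end{equation}

\subsection{Ulrich bundles and their resolutions}

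\sssec\label{sssec:ulrich}
Let $S$ be the homogeneous coordinate ring of $\PP^{n+c}$, and let $E$ be an Ulrich bundle of rank $r$ on $X$.
We use four standard facts.
\begin{enumerate}
\item[(U1)] The bundle $\pi_*E$ is trivial, of rank $r\delta$.
\item[(U2)] The $S$-module $M:=\bigoplus_tH^0(X,E(t))$ has a finite graded free resolution $L_\bullet$ in which $L_i$ is a direct sum of copies of $S(-i)$.
\item[(U3)] The bundle $E^\vee\otimes\omega_X(n+1)\simeq E^\vee(w)$ is Ulrich.
\item[(U4)] If $n\geq2$, the restriction of $E$ to a smooth hyperplane section is Ulrich.
\end{enumerate}
The first two are \cite[Proposition 2.1]{es03}.
The last two follow from the definition, by Serre duality and by the restriction sequence respectively.

\begin{lem}\label{lem:resolution}
There is an exact sequence $\dots\to F_1\to F_0\to E\to0$ on $X$ in which $F_l$ is a finite direct sum of line bundles $\CO_X(-s)$ with $s\leq ld/2$.
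\end{lem}

\begin{proof}
Let $R$ be the quotient of $S$ by the regular sequence defining $X$, so that $M$ is an $R$-module.
The construction of Shamash and Eisenbud (\cite{sh69}, \cite[\S7]{ei80}) turns $L_\bullet$ into a graded free resolution of $M$ over $R$.
Its $l$-th term is
$$
\bigoplus_{i+2j=l}L_i\otimes_S D^j\big(R(-d_1)\oplus\dots\oplus R(-d_c)\big),
$$
where $D^j$ is the $j$-th divided power.
The generators of the summand indexed by $(i,j)$ have degree at most $i+jd$.
Since $d\geq2$, this is at most $ld/2$.
Now sheafify.
\end{proof}

\subsection{Supernatural bundles}

\sssec
We recall a construction from \cite{es09}.
Let $\mu:(\PP^1)^n\to\PP^n$ be the map that multiplies $n$ binary linear forms.
It is finite and flat, and $\mu^*\CO(1)\simeq\CO(1,\dots,1)$.
For $b=(b_1,\dots,b_n)\in\ZZ^n$, define a vector bundle on $\PP^n$ by
$$
\CT_b:=\mu_*\CO(b_1-1,\dots,b_n-1).
$$
It does not depend on the order of the entries of $b$.
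For a scalar $t$, we write $b+t:=(b_1+t,\dots,b_n+t)$.

\begin{lem}\label{lem:test}
Let $b\in\ZZ^n$ and $t\in\ZZ$.
\begin{enumerate}
\item We have $\CT_b(t)\simeq\CT_{b+t}$ and $\CT_b^\vee\otimes\omega_{\PP^n}\simeq\CT_{-b}$.
\item We have $\chi(\CT_b(t))=\prod_{i}(t+b_i)$.
\item The group $H^j(\PP^n,\CT_b(-t))$ vanishes unless $j=\#\{i: b_i<t\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the projection formula and from duality for the finite flat map $\mu$.
For $s\in\ZZ$, the line bundle $\CO_{\PP^1}(s-1)$ has Euler characteristic $s$.
It has no $H^1$ if $s\geq0$, and no $H^0$ if $s\leq0$.
Parts (2) and (3) follow by the K\"unneth formula.
\end{proof}

\subsection{Riemann--Roch in odd dimension}\label{ssec:RR}

\sssec\label{sssec:odd}
If $n$ is even, a smooth hyperplane section of $X$ has the same multidegree and the same value of $m$.
By (U4), it is thus enough to prove Theorems \ref{mainthm:B} and \ref{mainthm:C} when $n=2m+1$.
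We make this assumption for the rest of Section \ref{ssec:RR}.

\sssec
We take Chern classes in $\ell$-adic cohomology, with $\ell\neq\operatorname{char}k$.
Let $h$ be the hyperplane class.
As $n$ is odd, the weak Lefschetz theorem and Poincar\'e duality give
$$
\bigoplus_iH^{2i}(X,\QQ_\ell(i))=\QQ_\ell[h]/(h^{n+1}).
$$
In particular, the Chern character of any bundle on $X$ is a polynomial in $h$.
Set
$$
U(h):=\prod_{j=1}^c\frac{1-e^{-d_jh}}{d_j(1-e^{-h})}\in\QQ[\![h]\!].
$$

\begin{lem}\label{lem:RR}
Let $V$ be a vector bundle on $X$ with $\ch(V)=\varphi(h)$, and let $F$ be a vector bundle on $\PP^n$. Then
$$
\chi(X,V\otimes\pi^*F)=\delta\cdot\Big[(\varphi U)(\partial_t)\;\chi(\PP^n,F(t))\Big]_{t=0}.
$$
If $E$ is an Ulrich bundle of rank $r$, then $\ch(E)=r/U(h)$.
\end{lem}

\begin{proof}
The Euler sequence and the normal bundle sequence give $\td(X)=U(h)\,\pi^*\td(\PP^n)$.
By Riemann--Roch, the left-hand side is therefore
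$$
\delta\int_{\PP^n}(\varphi U)(h)\ch(F)\td(\PP^n).
$$
Since $\chi(F(t))=\int_{\PP^n}e^{th}\ch(F)\td(\PP^n)$, the first formula follows.

Now take $V=E$ and $F=\CO(s)$, for all $s\in\ZZ$.
By (U1), we find that
$$
(\varphi U)(\partial_s)\binom{s+n}{n}=r\binom{s+n}{n}.
$$
The derivatives of orders $0,\dots,n$ of a polynomial of degree $n$ are linearly independent.
Hence $\varphi U\equiv r$ modulo $h^{n+1}$.
\end{proof}

\sssec
It will be useful to write $1/U$ in terms of the even power series
$$
A(x):=\prod_{j=1}^c\frac{d_j\sin(2x/d)}{\sin(2d_jx/d)} .
$$
Namely,
\begin{equation}\label{eqn:U-A}
\frac1{U(h)}=e^{wh/2}\prod_{j=1}^c\frac{d_j\sinh(h/2)}{\sinh(d_jh/2)}=e^{wh/2}\,A\Big(\frac{\ii\,d}{4}\,h\Big).
\end{equation}

\section{Tensor powers of Ulrich bundles}\label{sec:vanishing}

This section contains the geometric part of the argument.
We first prove the vanishing theorem, for which $n$ may have either parity.
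We then apply it to an eigenbundle of the cyclic permutation.

\subsection{Vanishing above a given degree}

\begin{defn}
Let $a\geq0$ be an integer.
A vector bundle $V$ on $X$ is \emph{$a$-bounded} if
$$
H^j(X,V(-t))=0
$$
for all integers $i\geq0$, $j>a+i$ and $t\leq id/2$.
\end{defn}

Taking $i=t=0$, we see that an $a$-bounded bundle has no cohomology in degrees greater than $a$.

\begin{lem}\label{lem:tensor}
If $V$ is $a$-bounded and $E$ is Ulrich, then $V\otimes E$ is $a$-bounded.
\end{lem}

\begin{proof}
Cut the resolution of Lemma \ref{lem:resolution} into short exact sequences
$$
0\to K_{l+1}\to F_l\to K_l\to0,\qquad K_0=E.
$$
Fix $i\geq0$, $j>a+i$ and $t\leq id/2$.
If $\CO_X(-s)$ is a summand of $F_l$, then $t+s\leq(i+l)d/2$.
As $j+l>a+(i+l)$, we get $H^{j+l}(X,V\otimes F_l(-t))=0$.
Hence the connecting maps
$$
H^{j+l}(X,V\otimes K_l(-t))\longrightarrow H^{j+l+1}(X,V\otimes K_{l+1}(-t))
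$$
are injective for all $l\geq0$.
These groups vanish once $j+l>n$, so $H^j(X,V\otimes E(-t))=0$.
\end{proof}

\subsection{Concentration in a single degree}

\begin{defn}
Let $0\leq a\leq n$ and $W\geq0$ be integers.
A vector $b\in\RR^n$ is \emph{$(a,W)$-admissible} if, up to the order of its entries,
$$
b=(u_0,\dots,u_{n-a-1},\,-W-v_0,\dots,-W-v_{a-1})
\qquad\text{with}\quad u_l,\,v_l\geq\lfloor ld/2\rfloor .
$$
\end{defn}

If $b$ is $(a,W)$-admissible, then $-b-W$ is $(n-a,W)$-admissible: the roles of the $u_l$ and the $v_l$ are exchanged.

\begin{thm}\label{thm:vanishing}
Let $E_1,\dots,E_q$ be Ulrich bundles on $X$, with $q\geq1$, and put $W:=(q-1)w$.
If $b\in\ZZ^n$ is $(a,W)$-admissible, then
$$
H^j(X,E_1\otimes\dots\otimes E_q\otimes\pi^*\CT_b)=0\qquad\text{for }j\neq a .
$$
\end{thm}

\begin{proof}
Denote the bundle in the statement by $B$.

\subsubsection*{Step 1}
We claim that $E_1\otimes\pi^*\CT_b$ is $a$-bounded.
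By (U1) and the projection formula, $H^j(X,E_1\otimes\pi^*\CT_b(-t))$ is a direct sum of copies of $H^j(\PP^n,\CT_b(-t))$.

Let $i\geq0$ and let $t\leq id/2$ be an integer.
For $l\geq i$ we have $u_l\geq\lfloor id/2\rfloor\geq t$.
So at most $a+i$ entries of $b$ are smaller than $t$, and the claim follows from Lemma \ref{lem:test}(3).

\subsubsection*{Step 2}
Applying Lemma \ref{lem:tensor} to $E_2,\dots,E_q$ in turn, we find that $B$ is $a$-bounded.
Thus $H^j(X,B)=0$ for $j>a$.

\subsubsection*{Step 3}
By (U3), the bundles $E_i':=E_i^\vee(w)$ are Ulrich.
Using \eqref{eqn:adjunction} and Lemma \ref{lem:test}(1), we compute
$$
B^\vee\otimes\omega_X
\simeq E_1'\otimes\dots\otimes E_q'\otimes\pi^*(\CT_b^\vee\otimes\omega_{\PP^n})(w-qw)
\simeq E_1'\otimes\dots\otimes E_q'\otimes\pi^*\CT_{-b-W}.
$$
Since $-b-W$ is $(n-a,W)$-admissible, Steps 1 and 2 show that this bundle has no cohomology in degrees greater than $n-a$.
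By Serre duality, $H^j(X,B)=0$ for $j<a$.
\end{proof}

\subsection{An inequality for the rank}

\sssec
From now on, $n=2m+1$ and $E$ is an Ulrich bundle of rank $r$.
For a power series $G(x)=\sum G_jx^j$ and a polynomial $P(y)=\sum P_jy^j$, we set
$$
\langle G,P\rangle:=\sum_jj!\,G_jP_j=\big[G(\partial_y)P\big]_{y=0}=\big[P(\partial_x)G\big]_{x=0}.
$$
For a real number $\nu\geq0$, consider the polynomial
$$
Q_\nu(y):=\prod_{l=0}^{m-1}\big(y^2+(\nu+2l)^2\big).
$$

\begin{prop}\label{prop:inequality}
Let $q$ be a prime different from $\operatorname{char}k$. Then
$$
r^{q-1}\,\big\langle A(x)^{q-1},\,Q_{(q-1)\lambda}\big\rangle
\;\geq\;
\Big\langle \frac{A(qx)}{A(x)},\,Q_{(q-1)\lambda}\Big\rangle .
$$
\end{prop}

\begin{proof}
Put $W:=(q-1)w$ and
$$
G(x):=r^qA(x)^{q-1}-r\,\frac{A(qx)}{A(x)} .
$$
We have to show that $\langle G,Q_{(q-1)\lambda}\rangle\geq0$.

\subsubsection*{Step 1}
Let $\zeta\in k$ be a primitive $q$-th root of unity, and let $V\subset E^{\otimes q}$ be the $\zeta$-eigenbundle of the cyclic permutation of the factors.
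It is a direct summand of $E^{\otimes q}$.

We compute $\ch(V)$ by the splitting principle.
Suppose that $E$ is filtered with line bundle quotients $N_1,\dots,N_r$.
Then $V$ is filtered with one quotient $N_{i_1}\otimes\dots\otimes N_{i_q}$ for each free orbit of $\ZZ/q$ on $\{1,\dots,r\}^q$.
As $q$ is prime, the other orbits are the constant tuples.
Therefore
$$
q\ch(V)=\ch(E)^q-\psi^q\ch(E),
$$
where $\psi^q$ multiplies the component in $H^{2i}$ by $q^i$.
By Lemma \ref{lem:RR} and \eqref{eqn:U-A}, it follows that
$$
q\ch(V)\,U(h)=\frac{r^q}{U(h)^{q-1}}-r\,\frac{U(h)}{U(qh)}=e^{Wh/2}\,G\Big(\frac{\ii\,d}{4}\,h\Big).
$$

\subsubsection*{Step 2}
For $b\in\RR^n$, define
$$
\Phi(b):=(-1)^m\Big[G\Big(\frac{\ii\,d}{4}\,\partial_t\Big)\prod_{i=1}^n(t+b_i)\Big]_{t=W/2}.
$$
This is a real number, since $G$ is even.
The operator $e^{W\partial_t/2}$ is the translation by $W/2$.
So Step 1, together with Lemmas \ref{lem:RR} and \ref{lem:test}(2), gives
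$$
\delta\,\Phi(b)=(-1)^m\,q\,\chi(X,V\otimes\pi^*\CT_b)\qquad\text{for }b\in\ZZ^n .
$$
If $b\in\ZZ^n$ is $(m,W)$-admissible, then $V\otimes\pi^*\CT_b$ has cohomology only in degree $m$, by Theorem \ref{thm:vanishing}.
In this case
$$
\delta\,\Phi(b)=q\dim H^m(X,V\otimes\pi^*\CT_b)\geq0 .
$$

\subsubsection*{Step 3}
The function $\Phi$ is affine in each coordinate separately.
Its value at a point of a unit cube is therefore a convex combination of its values at the vertices.
With the order of the entries fixed, the $(m,W)$-admissible vectors form a product of half-lines with integral endpoints.
Hence $\Phi(b)\geq0$ for all real $(m,W)$-admissible $b$.

We apply this with $u_l=v_l=ld/2$ for $0\leq l<m$, and with $u_m$ large.
Dividing by $u_m$ and letting $u_m\to\infty$, we obtain
$$
(-1)^m\Big[G\Big(\frac{\ii\,d}{4}\,\partial_t\Big)\prod_{l=0}^{m-1}\Big(t+\frac{ld}2\Big)\Big(t-W-\frac{ld}2\Big)\Big]_{t=W/2}\geq0 .
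$$
Finally, substitute $t=\frac W2+\frac{\ii\,d}{4}\,y$.
Then $\frac{\ii\,d}{4}\,\partial_t=\partial_y$ and, because $2W/d=(q-1)\lambda$,
$$
\Big(t+\frac{ld}2\Big)\Big(t-W-\frac{ld}2\Big)=-\frac{d^2}{16}\Big(y^2+\big((q-1)\lambda+2l\big)^2\Big).
$$
The inequality becomes $(d/4)^{2m}\langle G,Q_{(q-1)\lambda}\rangle\geq0$.
\end{proof}

\section{The exponential bounds}\label{sec:estimates}

It remains to estimate the two sides of Proposition \ref{prop:inequality}.
We compare them with the corresponding expressions for intersections of quadrics, where $A(x)$ is a power of $\sec x$.

\subsection{Comparison with quadrics}

\sssec
For real power series $G$ and $G'$, write $G\preceq G'$ if $G'-G$ has nonnegative coefficients.
If $0\preceq G\preceq G'$, then $0\preceq\exp G\preceq\exp G'$.
If in addition $0\preceq P\preceq P'$ are polynomials, then $\langle G,P\rangle\leq\langle G',P'\rangle$.
Note also that $0\preceq Q_\nu\preceq Q_{\nu'}$ for $0\leq\nu\leq\nu'$.

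\begin{lem}\label{lem:comparison}
Suppose that $d_1=\dots=d_e$, and let $q\geq2$. Then $e\leq\lambda$, and
$$
0\preceq A(x)\preceq\sec^\lambda x,
\qquad\qquad
0\preceq\Big(\frac{\cos x}{\cos qx}\Big)^e\preceq\frac{A(qx)}{A(x)} .
$$
\end{lem}

\begin{proof}
By Euler's product formula, $\log(x/\sin x)=\sum_{s\geq1}\gamma_sx^{2s}$ with all $\gamma_s>0$.
Consequently
$$
\log\sec x=\sum_{s\geq1}\gamma_s4^s(1-4^{-s})\,x^{2s},
\qquad
\log A(x)=\sum_{s\geq1}\gamma_s4^s\sigma_s\,x^{2s},
\qquad
\sigma_s:=\sum_{j=1}^c\frac{d_j^{2s}-1}{d^{2s}} .
$$
We claim that
\begin{equation}\label{eqn:sigma}
e\,(1-4^{-s})\leq\sigma_s\leq\lambda\,(1-4^{-s}).
\end{equation}
Each of the first $e$ terms of $\sigma_s$ equals $1-d^{-2s}\geq1-4^{-s}$, which proves the left inequality.
For the right one, sum over $j$ the estimates
$$
\frac{d_j^{2s}-1}{d^{2s}}
=\frac{d_j-1}{d}\sum_{i=0}^{2s-1}\frac{d_j^{\,i}}{d^{2s-1}}
\leq\frac{d_j-1}{d}\sum_{i=0}^{2s-1}2^{-i}
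=\frac{2(d_j-1)}{d}\,(1-4^{-s}).
$$

From \eqref{eqn:sigma} we get $e\leq\lambda$ and $0\preceq e\log\sec x\preceq\log A(x)\preceq\lambda\log\sec x$.
The operation $G(x)\mapsto G(qx)-G(x)$ multiplies the coefficient of $x^{2s}$ by $q^{2s}-1\geq 0$, so it preserves $\preceq$.
The lemma follows by exponentiating.
\end{proof}

\subsection{Powers of the secant}

\begin{lem}\label{lem:secant}
For every real number $\nu>0$ and every integer $e\geq1$, we have
$$
\big\langle\sec^\nu x,\,Q_\nu\big\rangle=(\nu)_{2m},
\qquad
\Big\langle\Big(\frac{\cos x}{\cos2x}\Big)^e,\,Q_e\Big\rangle\geq2^{\,m+1-e}(e)_{2m},
\qquad
\Big\langle\frac{\cos x}{\cos3x},\,Q_0\Big\rangle=4^m(2m)! .
$$
\end{lem}

\begin{proof}
Differentiating twice gives $(\partial_x^2+\nu^2)\sec^\nu x=\nu(\nu+1)\sec^{\nu+2}x$.
By iteration,
\begin{equation}\label{eqn:secant}
Q_\nu(\partial_x)\sec^\nu x=(\nu)_{2m}\sec^{\nu+2m}x\qquad\text{for }|x|<\pi/2 .
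\end{equation}
Evaluating at $0$ proves the first formula.

For the second, let $f_\pm(x):=\sec(x\pm\pi/4)$. Then
$$
f_++f_-=2\sqrt2\,\frac{\cos x}{\cos2x},\qquad f_+f_-=2\sec2x,\qquad f_-(x)=f_+(-x).
$$
All derivatives of $\sec$ are nonnegative on $[0,\pi/2)$, so $f_+\succeq0$.
The series $f_+^j+f_-^j$ is twice the even part of $f_+^j$, hence it has nonnegative coefficients too.
Group the terms of the binomial expansion of $(f_++f_-)^e$ in symmetric pairs.
Since $f_+f_-\succeq0$, we get $(f_++f_-)^e\succeq f_+^e+f_-^e$.
Evaluating \eqref{eqn:secant} at $\pm\pi/4$, we conclude that
$$
\Big\langle\Big(\frac{\cos x}{\cos2x}\Big)^e,\,Q_e\Big\rangle
\geq(2\sqrt2)^{-e}\cdot2\,(e)_{2m}\,(\sqrt2)^{e+2m}
=2^{\,m+1-e}(e)_{2m}.
$$

The third formula is trivial for $m=0$, so let $m\geq1$.
We have $\partial_x^2\log\sec x=\sec^2x$.
Applying the remaining $m-1$ factors of $Q_0(\partial_x)$ as above gives $Q_0(\partial_x)\log\sec x=(2m-1)!\sec^{2m}x$.
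One more differentiation yields
$$
Q_0(\partial_x)\tan x=(2m)!\,\sec^{2m}x\,\tan x .
$$
It now suffices to evaluate at $\pm\pi/3$ and to use the identity
$$
\frac{\cos x}{\cos3x}=\frac1{2\cos2x-1}=\frac{\tan(x+\pi/3)-\tan(x-\pi/3)}{2\sqrt3}.
$$
\end{proof}

\subsection{Proof of Theorem \ref{mainthm:B}}

\sssec
By Section \ref{sssec:odd}, we may assume that $n=2m+1$.
Let $q$ be a prime different from $\operatorname{char}k$.
Lemmas \ref{lem:comparison} and \ref{lem:secant} give
$$
\big\langle A(x)^{q-1},\,Q_{(q-1)\lambda}\big\rangle
\leq\big\langle\sec^{(q-1)\lambda}x,\,Q_{(q-1)\lambda}\big\rangle
=\big((q-1)\lambda\big)_{2m}.
$$
Combining this with Proposition \ref{prop:inequality} and with the second comparison in Lemma \ref{lem:comparison}, we obtain
\begin{equation}\label{eqn:final}
r^{q-1}\,\big((q-1)\lambda\big)_{2m}\;\geq\;\Big\langle\Big(\frac{\cos x}{\cos qx}\Big)^e,\,Q_{(q-1)\lambda}\Big\rangle .
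\end{equation}

\sssec
For part (1), take $q=2$.
Since $Q_\lambda\succeq Q_e$, Lemma \ref{lem:secant} shows that the right-hand side of \eqref{eqn:final} is at least $2^{\,m+1-e}(e)_{2m}$.

For part (2), take $q=3$ and $e=1$.
Since $Q_{2\lambda}\succeq Q_0$, the right-hand side of \eqref{eqn:final} is at least $4^m(2m)!$. \qed

\subsection{Proof of Theorem \ref{mainthm:A}}

\sssec
For an integer $N\geq1$, let $C_N:=(N)_{2m}/(2m)!$.
This is the coefficient of $\tau^{2m}$ in $(1-\tau)^{-N}$, a series with nonnegative coefficients.
Hence
\begin{equation}\label{eqn:CN}
C_N=\prod_{i=1}^{N-1}\frac{2m+i}{i}\leq n^{N-1},
\qquad\text{and}\qquad
C_N\leq\tau^{-2m}(1-\tau)^{-N}\quad\text{for }0<\tau<1 .
\end{equation}

\sssec
Let $r=\uc(X)$, and recall that $\lambda<2c$.
If $\operatorname{char}k\neq2$, then Theorem \ref{mainthm:B}(1) with $e=1$ gives $r\geq2^m/C_{2c}$.
By \eqref{eqn:CN},
$$
r\geq\frac{2^m}{n^{2c-1}}\qquad\text{and}\qquad r\geq(2\tau^2)^m(1-\tau)^{2c}.
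$$
If $\operatorname{char}k=2$, then Theorem \ref{mainthm:B}(2) gives $r^2\geq4^m/C_{4c}$, so that
$$
r\geq\frac{2^m}{n^{2c-1/2}}\qquad\text{and}\qquad r\geq(2\tau)^m(1-\tau)^{2c}.
$$
In both cases the two inequalities of Theorem \ref{mainthm:A} follow. \qed

\section{The case of arbitrary codimension}\label{sec:any-codim}

We end with the proof of Theorem \ref{mainthm:C}, which uses only the Chern character of $E$.
As before, we may assume that $n=2m+1$.

\subsection{A Hankel matrix}

\begin{lem}\label{lem:hankel}
The matrix $H:=\big(A^{(i+j)}(0)\big)_{0\leq i,j\leq m}$ is positive definite.
\end{lem}

\begin{proof}
Euler's product formula gives
$$
A(x)=\prod_{j=1}^c\ \prod_{l\geq1,\ d_j\nmid l}\frac1{1-a_{j,l}^2\,x^2},
\qquad a_{j,l}:=\frac{2d_j}{\pi ld}.
$$
The factor $(1-a^2x^2)^{-1}$ is the moment generating function of the Laplace distribution, whose density is $e^{-|y|/a}/(2a)$.
Take independent Laplace variables with parameters $a_{j,l}$.
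Since $\sum a_{j,l}^2<\infty$, their sum converges to a real random variable $Y$ whose moment generating function is $A$ near $0$.

Thus $H$ is the Gram matrix of $1,Y,\dots,Y^m$ for the expectation of the product.
The variable $Y$ has a density, so these are linearly independent.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm:C}}

\sssec
Suppose that $E$ is an Ulrich bundle of rank $r\leq m$.
By Lemma \ref{lem:RR}, each $c_i(E)$ is a rational multiple of $h^i$.
These classes vanish for $i>r$.
So there are complex numbers $\xi_1,\dots,\xi_r$ with $c(E)=\prod_s(1+\xi_sh)$.
By Newton's identities,
$$
\frac{r}{U(h)}=\ch(E)\equiv\sum_{s=1}^re^{\xi_sh}\pmod{h^{2m+2}} .
$$

\sssec
In view of \eqref{eqn:U-A}, there are complex numbers $\eta_1,\dots,\eta_r$ such that $rA(x)\equiv\sum_se^{\eta_sx}$ modulo $x^{2m+2}$.
It follows that
$$
rH=\sum_{s=1}^r\big(\eta_s^{\,i+j}\big)_{0\leq i,j\leq m}
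$$
is a sum of $r$ matrices of rank one.
But $H$ has rank $m+1>r$ by Lemma \ref{lem:hankel}, a contradiction. \qed

\end{document}
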